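\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\{0,1\}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tM}{\widetilde M}
\newcommand{\D}{\mathcal{D}}

\title{Pseudorandom Generators for Width-4 Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit pseudorandom generator with seed length
$\tO(\log^{5/3}n)\cdot\poly(1/\eps)$ that $\eps$-fools ordered read-once
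branching programs of width $4$ and length $n$. The best published seed length
for this class was Nisan's $O(\log^2 n)$, even at constant error.

The analysis rests on two ideas:
\begin{enumerate}
\item A \emph{two-rail expansion}, which reduces width $4$ to the task of
fooling width-$3$ programs conditioned on a simple event of polynomially small
probability.
\item Reusing \emph{one random matrix at all scales}. A product over $S_3$
cannot detect the reuse, even after conditioning on an affine subspace.
Otherwise the Walsh--Hadamard matrix would be close to a low-rank matrix over
$\F_3$, contrary to the recent rigidity theorem of Cao, Qi and Wang.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

How many random bits are needed to fool all algorithms that use little memory?
The standard model for this question is the read-once branching program. The
recently announced proof that $\mathsf{L}=\mathsf{BPL}$ \cite{Ope26a} does not
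construct a pseudorandom generator, and the question remains open even for
algorithms with two bits of memory.

\begin{definition}
A \textsf{read-once branching program (ROBP)} of width $w$ and length $n$ has
sets of states $V_0,\dots,V_n$, each of size $w$. Its $p$-th \textsf{layer}
consists of two maps $V_{p-1}\to V_p$, and the input bit $x_p$ selects one of
them. The program outputs $1$ if the selected maps take a start state in $V_0$
to an accepting state in $V_n$, and $0$ otherwise. An \textsf{unordered} ROBP
may first permute its variables. All other programs in this paper are ordered.
\end{definition}

\begin{definition}
A distribution $\D$ on $\B^n$ \textsf{$\eps$-fools} a function $f$ if the
expectations of $f$ under $\D$ and under the uniform distribution differ by at
most $\eps$. We call $\D$ \textsf{explicit with seed length $s$} if it can be
sampled from $s$ uniform bits in polynomial time. The sampler is a
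\textsf{pseudorandom generator (PRG)}.
\end{definition}

Nisan's generator \cite{Nis92} has seed length $O(\log n\cdot\log(nw/\eps))$.
Small-biased distributions give logarithmic seed length for width $2$. Meka,
Reingold and Tal \cite{MRT19} obtained $\tO(\log n\cdot\log(1/\eps))$ for width
$3$.\footnote{We write $\tO(t)$ for $t\cdot(\log t)^{O(1)}$. Logarithms are in
base $2$.} For larger constant widths, nearly logarithmic seeds are known for
special classes, such as permutation and regular programs
\cite{KNP11,BRRY14,CDG26}. For general programs of width $4$, no published
generator improves on $\log^2 n$; see the accounts in \cite{DH25,CDG26}. Doron
and Hoza \cite{DH25} showed that better low-error PRGs for permutation programs
would give better \emph{hitting sets} for width $4$. We give an unconditional
PRG with a smaller exponent.

\begin{thm}[Main Theorem]\label{thm:main}
For every $\eps>0$ there is an explicit PRG that $\eps$-fools width-$4$ ROBPs of
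length $n$, with seed length $\tO(\log^{5/3}n)\cdot\poly(1/\eps)$.
\end{thm}

The proof goes through two generators with \emph{relative} error. Call a
width-$3$ ROBP \textsf{leaky} if every $V_p$ has a dead state, both maps of each
layer send the dead state to the next dead state, and the last dead state
rejects.

\begin{thm}\label{thm:relative}
For every $\gamma\in(0,1)$ there is an explicit distribution $\D$ on $\B^n$,
with seed length $\tO(\log^{5/3}n)\cdot\poly(1/\gamma)$, with the following
property. Let $g$ be a product of at most four width-$3$ ROBPs and let $e$ be a
product of at most four leaky ROBPs, where all these programs read disjoint sets
of variables. Then
\[
\Big|\E_{x\sim\D}[g(x)e(x)]-\E[g]\E[e]\Big|\le\gamma\cdot\E[e]+n^{-2}.
\]
\end{thm}

An \textsf{$S_3$-product} is a function
$\pi(x)=\pi_n(x_n)\circ\dots\circ\pi_1(x_1)$, where $\pi_p:\B\to S_3$. It
\textsf{ignores} $x_p$ if $\pi_p(0)=\pi_p(1)$. A \textsf{system} is a tuple of
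$S_3$-products. It is \textsf{disjoint} if each variable is ignored by all but
at most one of its members.

\begin{thm}\label{thm:products}
Let $R\ge1$, $\gamma\in(0,1)$ and $m=O(\log n)$. There is an explicit random
variable $X\in\F_2^n$, with seed length
$\tO(\log^{5/3}n)\cdot\poly(2^R/\gamma)$, with the following property. For every
disjoint system $\pi=(\pi^1,\dots,\pi^R)$, every $\phi:S_3^R\to[0,1]$, and every
affine subspace $W\subseteq\F_2^n$ of codimension at most $m$,
\[
\big|\E[\phi(\pi(X))\one_W(X)]-\E[\phi(\pi(U_n))\one_W(U_n)]\big|
\le\gamma\cdot\Pr[U_n\in W].
\]
\end{thm}

The proof of Theorem~\ref{thm:products} uses one very recent result as a black
box: the rigidity theorem of Cao, Qi and Wang \cite{CQW26}, stated below as
Theorem~\ref{thm:rigid}. We do not reach nearly logarithmic seed length, and the
argument does not cover width $5$ or unordered programs. For error below
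$(\log n)^{-c}$, where $c>0$ is a small constant, Nisan's bound remains better.

\subsection{What changes at width 4}

The generator of \cite{MRT19} belongs to the iterated-restrictions framework of
\cite{AW85,GMRTV12}. Its analysis shows that a restricted width-$3$ program is
approximated by one with few collisions. This fails at width $4$. Consider
\[
f=\bigvee_{k=1}^{2^m}\big(g_k\wedge\lambda_{k,1}\wedge\dots\wedge\lambda_{k,m}\big),
\qquad m=\tfrac12\log n,
\]
where each $g_k$ tests the value of an $S_3$-product at a point, each
$\lambda_{k,i}$ is a parity, and these functions read long consecutive intervals
of variables. Three states suffice to evaluate one term, and the fourth records
that some term was satisfied.

A restriction that keeps a $1/\poly\log n$ fraction of the variables alive
typically leaves the shape of $f$ intact. To estimate $\E[f]$ term by term, we
need each term's probability up to a small \emph{relative} error. Generators for
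permutation programs achieve this when run with additive error about $n^{-1/2}$,
but their seed length is then quadratic in $\log n$.
Theorem~\ref{thm:products} gives the relative guarantee directly.

\section{Proof Overview}

\subsection{Two rails}

Suppose that a stretch of a width-$4$ program remembers something about its
initial state. Then at every time there are two likely states with very
different futures. These form two \emph{rails}, and the expected number of
crossings between the rails is bounded. A crossing travels through the two
remaining states, so a leaky program detects it. Between crossings, the program
avoids one rail and has width $3$.

Expanding in the number of crossings gives the tests of
Theorem~\ref{thm:relative}. There are polynomially many tests, but their
probabilities have bounded sum, so relative error suffices. The INW generator
\cite{INW94} then joins the stretches together. The rails are related to the
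decomposition--separation theory of nonhomogeneous Markov chains \cite{Son08}.

\subsection{Removing collisions}

The tests of Theorem~\ref{thm:relative} have width $3$, and we simplify them by
a variant of the collision analysis in \cite{MRT19}. After two pseudorandom
restrictions, $g$ is essentially a function of a few $S_3$-products, and $e$
is essentially a function of $O(\log n)$ parities. This is the setting of
Theorem~\ref{thm:products}.

\subsection{One matrix for all scales}

Every system of $S_3$-products has a scale at which it can be fooled with
polynomially small error, using a seed $w$ of $\tO(\log n)$ bits. There are
$\log n$ possible scales, so independent seeds would cost $\log^2n$. For
commutative tests, Gopalan, Kane and Meka \cite{GKM15} recycle the seeds of
different scales by reordering the variables. We cannot reorder.

Instead we choose one matrix $V$ over $\F_2$ with $\ell$ rows, and give scale
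$i$ the seed $u_iV$, where $u_i\in\F_2^\ell$. This resembles the
Nisan--Zuckerman generator \cite{NZ96}. An entropy argument does not apply,
though: the other scales reveal $V$, and we condition on $m\gg\ell$ linear
equations.

We therefore add independent small-biased noise at every $\Delta$-th scale. It
absorbs the linear equations, so the conditioned test becomes a bounded function
of the pair $(w,V)$. An $S_3$-product is a sum of characters over $\F_3$
\cite{Bar85}. We use this to show that the function is an average of Boolean
matrices of $\F_3$-rank $2^{O(\Delta)}$. By rigidity, such matrices cannot tell
$(uV,V)$ from uniform once $\ell\gg\Delta^2$. The seed length is
$\tO(\log n)\cdot(\Delta^2+\Delta^{-1}\log n)$, and we take
$\Delta=\log^{1/3}n$.

\subsection{Organization}

Section~\ref{sec:prelim} collects the results that we cite.
Section~\ref{sec:rank} turns rigidity into a statement about pseudorandomness.
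Sections~\ref{sec:products}, \ref{sec:relative} and \ref{sec:main} prove
Theorems~\ref{thm:products}, \ref{thm:relative} and \ref{thm:main},
respectively. Each uses only the main statement of the section before it.

\section{Preliminaries}\label{sec:prelim}

We identify $\B$ with $\F_2$. We write $U_n$ for a uniform string and $\E[f]$
for $\E[f(U_n)]$. Throughout, $n$ is a sufficiently large power of two. A
\textsf{character} is a function $(-1)^{\lambda(x)}$ with $\lambda$ linear.

\subsection{Small-biased distributions and other generators}

A distribution is \textsf{$\delta$-biased} if it $\delta$-fools every character.
Such distributions are explicit with seed length $O(\log(n/\delta))$
\cite{NN93}. The absolute values of the Fourier coefficients of an affine
subspace sum to $1$, so its indicator is $\delta$-fooled. A function of $k$
affine forms that is bounded by $1$ in absolute value is $2^k\delta$-fooled.

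\begin{theorem}[\cite{BRRY14}]\label{thm:BRRY}
Width-$w$ ROBPs in which all maps are bijections are $\eps$-fooled by an
explicit PRG with seed length $O(\log n\cdot\log(w\log n/\eps))$.
\end{theorem}

\begin{theorem}[\cite{GMRTV12}]\label{thm:rect}
There is an explicit distribution on $(\B^k)^n$, with seed length
$\tO(k+\log(n/\eps))$, that $\eps$-fools the indicator of every product set
$A_1\times\dots\times A_n$.
\end{theorem}

\subsection{Restrictions}

A \textsf{restriction} $\rho$ fixes some variables and leaves the others
\textsf{live}. We write $f|_\rho$ for the restricted function.

\begin{theorem}[{\cite[proof of Lemma 4.2]{FK18}, using \cite{CHRT18}}]\label{thm:FK}
For $1\le d\le n$ and $\delta\in(0,1)$ there is an explicit distribution on
restrictions, with seed length $O(d\log(n/\delta)\log\log n)$, such that:
\begin{enumerate}
\item $|\E_\rho\E[f|_\rho]-\E[f]|\le\delta$ for every unordered ROBP $f$ of
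width at most $9$;
\item any $k$ given variables are all live with probability at most
$2^{-dk}+\delta$.
\end{enumerate}
\end{theorem}

This distribution consists of $d$ independent Forbes--Kelley rounds. Each round
keeps an almost $O(\log(n/\delta))$-wise independent half of the variables
alive, which gives the second item.

\subsection{Products over \texorpdfstring{$S_3$}{S3}}

We identify $S_3$ with the maps $t\mapsto\pm t+c$ of $\F_3$. The coefficient of
$t$ is the sign of the permutation, so $\pi$ is determined by $\sgn(\pi)$ and
its value at $0$, which we denote by $\pi[0]$. The sign of an $S_3$-product is
plus or minus a character of its input. For an interval $I$, we write $\pi_I$
for the product of the factors in $I$.

\begin{fact}[cf.\ \cite{MRT19}]\label{fact:min}
Every value taken by an $S_3$-product has probability at least $1/32$.
\end{fact}
\begin{proof}
Add one factor at a time. The size of the support never decreases. If it stays
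the same, both choices of the factor map the old support onto the new one, so
the least positive probability does not decrease. Otherwise this probability at
worst halves, and that happens at most five times.
\end{proof}

\subsection{Matrix rigidity}

All ranks are over $\F_3$. Rank is subadditive under sums and submultiplicative
under entrywise products.

\begin{theorem}[Cao, Qi and Wang \cite{CQW26}]\label{thm:rigid}
There is a constant $c_0>0$ such that the following holds for all large $\ell$.
Every $2^\ell\times2^\ell$ matrix over $\F_3$ of rank at most $2^{\sqrt\ell}$
differs from $H=((-1)^{\langle a,b\rangle})_{a,b\in\F_2^\ell}$ in at least a
$c_0$ fraction of its entries.
\end{theorem}

Their theorem holds in every characteristic other than two. Its proof builds on
work on the asymptotic spectrum of tensors \cite{Ope26b}.

\section{From rigidity to pseudorandomness}\label{sec:rank}

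In this section we show that a low-rank test cannot distinguish a random vector
in the row space of $V$ from a uniform vector. The bound does not depend on the
length of the rows. As in \cite{FSUV13}, a random self-reduction takes the place
of a hybrid argument. The amplification step uses standard interpolation of
symmetric functions (see \cite{AW15}).

\begin{lemma}\label{lem:rank}
Let $\ell\ge2$, and let $P:\F_2^s\times\F_2^{\ell\times s}\to\B$ be a matrix of
rank at most $t$. For independent uniform $u\in\F_2^\ell$,
$V\in\F_2^{\ell\times s}$ and $w\in\F_2^s$,
\[
\big|\E[P(uV,V)]-\E[P(w,V)]\big|\le O\big(\log(t\ell)/\sqrt\ell\big).
\]
The same bound holds for any average of such matrices.
\end{lemma}

\begin{proof}
Let $p_0=\E[P(uV,V)\mid u\ne0]$, $p_1=\E[P(w,V)]$ and $\theta=|p_0-p_1|$. The
conditioning changes the first expectation by at most $2^{-\ell}$, so it
suffices to bound $\theta$. We may assume that $\ell$ is large and
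$\theta\ge1/\sqrt\ell$.

Choose $G\in\mathrm{GL}_\ell(\F_2)$, $V_0\in\F_2^{\ell\times s}$ and a row
vector $z\in\F_2^s$ independently and uniformly. For a row vector $a$ and a
column vector $b$ of length $\ell$, put
\[
Q(a,b)=P\big(aGV_0,\;V_0+G^{-1}bz\big).
\]
The matrix $Q$ is obtained by selecting rows and columns of $P$, so its rank is
at most $t$. Fix $a\neq0$ and $b$. Then $u=aG$ is a uniform nonzero vector, and
$V=V_0+G^{-1}bz$ is uniform and independent of $(G,z)$. Also
$aGV_0=uV+\langle a,b\rangle z$. Hence $\E[Q(a,b)]=p_{\langle a,b\rangle}$.

Let $K$ be a constant with $1/(4K^2)\le c_0/2$. Take
$k=\lceil(3K/\theta)^2\rceil$ independent copies $Q_1,\dots,Q_k$ of $Q$, and let
$S(a,b)$ be their sum over the integers. By Chebyshev's inequality, $S(a,b)$ is
within $K\sqrt k$ of $kp_{\langle a,b\rangle}$ except with probability $c_0/2$.
The two windows around $kp_0$ and $kp_1$ are disjoint. The integers in them lie
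in a range $\{s_0,\dots,s_0+d\}$ with $d=O(1/\theta)$.

By Newton interpolation, some integer combination of $\binom{S-s_0}{i}$, for
$0\le i\le d$, equals $1$ on the first window and $-1$ on the second. By
Vandermonde's identity it is also an integer combination of the $\binom Si$ with
$i\le d$. These are the elementary symmetric polynomials in $Q_1,\dots,Q_k$.
Reducing modulo $3$ gives a random matrix of rank at most
$\sum_{i\le d}\binom ki t^i\le(kt+1)^d$. It differs from $H$ in an expected
fraction at most $c_0/2+2^{-\ell}<c_0$ of the entries.
Theorem~\ref{thm:rigid} now gives $d\log(kt+1)>\sqrt\ell$. Since $k=O(\ell)$,
the lemma follows.
\end{proof}

\section{Fooling \texorpdfstring{$S_3$}{S3}-products on affine subspaces}\label{sec:products}

In this section we prove Theorem~\ref{thm:products}. We first identify a local
source of mixing, which we call a twist. We then show that many twists survive
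when each block of variables is replaced by a single bit. Finally we describe
and analyze the generator.

\subsection{Twists}

\begin{definition}
A \textsf{twist} of a system is an interval $[p,p']$, possibly with $p=p'$, such
that for some member $\pi^a$:
\begin{enumerate}
\item all other members ignore $x_p$ and $x_{p'}$;
\item $\pi^a$ ignores the variables strictly between $p$ and $p'$;
\item $\pi^a_{[p,p']}$ takes two distinct values of the same sign.
\end{enumerate}
\end{definition}

Adding a fixed string to the input does not change the twists. The next two
claims give a form of the usual dichotomy for group products \cite{KNP11}: a
product either stays in a small subgroup or mixes. Let $\omega=e^{2\pi i/3}$.

\begin{claim}\label{claim:free}
If an interval $I$ contains no twist of a disjoint system, then each $\pi^a_I$
is determined by its sign.
\end{claim}
\begin{proof}
Let $p_1<\dots<p_h$ be the positions in $I$ that $\pi^a$ does not ignore. The
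intervals $[p_k,p_k]$ and $[p_k,p_{k+1}]$ satisfy the first two conditions, so
they violate the third. Thus flipping $x_{p_k}$ changes the sign, and flipping
both $x_{p_k}$ and $x_{p_{k+1}}$ preserves the product. Two inputs with the same
sign differ in an even number of the positions $p_k$, so such double flips
connect them.
\end{proof}

\begin{claim}\label{claim:mix}
Suppose that a system of at most $R$ products, not necessarily disjoint, has $N$
pairwise disjoint twists. Let $F=\sum_a\alpha_a\pi^a[0]$, where all
$\alpha_a\in\F_3$ are nonzero. Then $|\E[\omega^F\chi]|\le2^R\cdot0.94^N$ for
every character $\chi$.
\end{claim}
\begin{proof}
Let $\sigma$ be the unitary representation of $S_3$ on the vectors in
$\mathbb C^{\F_3}$ whose coordinates sum to zero. Then $\omega^{\alpha_a\pi[0]}$
is the pairing of $\sigma(\pi)(e_0-\frac13\one)$ with the vector
$(\omega^{\alpha_at})_{t\in\F_3}$. The norms of these two vectors multiply to
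$\sqrt2$. It therefore suffices to bound the operator norm of
$\E[\chi\cdot\bigotimes_a\sigma(\pi^a)]$ by $0.94^N$.

This expectation is the ordered product of the corresponding expectations over
the twists and the gaps between them. Every factor has norm at most $1$. In a
twist $[p,p']$, fix all variables except $x_p$ and $x_{p'}$. The remaining
matrix is $\pm\sigma(\pi^a_{[p,p']})$ tensored with a fixed unitary matrix. Two
of the at most four settings give permutations that differ by a $3$-cycle $c$.
The eigenvalues of $\sigma(c)$ are $\omega^{\pm1}$, so
$\|I\pm\sigma(c)\|\le\sqrt3$. Hence the factor has norm at most
$(2+\sqrt3)/4<0.94$.
\end{proof}

\subsection{Replacing blocks by bits}

The \textsf{$j$-blocks} are the consecutive intervals of length $2^j$ that
partition $[n]$. A family of twists is \textsf{$j$-separated} if no $j$-block
meets two of them. A \textsf{$j$-block map} $Z:\B^{n/2^j}\to\B^n$ is specified
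by two strings $z_b^0,z_b^1$ for each $j$-block $b$. On input $y$, it writes
$z_b^{y_b}$ in block $b$.

Such a map is affine. If $\pi$ is a system, then $\pi(Z(y))$ is a system in $y$,
which need not be disjoint. A twist $[p,p']$ \textsf{survives} if $[b,b']$ is a
twist of the new system, where $b$ and $b'$ are the blocks containing $p$ and
$p'$. Put $\kappa=\frac12(6^{-R}/32)^4$.

\begin{lemma}\label{lem:block}
For all $j,R,N$ there is an explicit distribution on $j$-block maps, with seed
length $\tO(N+R\log n)$, with the following property. Take any system of at most
$R$ products and any $j$-separated family of $N'\le N$ twists. Except with
probability $2e^{-\kappa N'/4}$, at least $\kappa N'$ of these twists survive.
For $j=0$ the map is the identity.
\end{lemma}

\begin{proof}
Assume $j\ge1$. Each $z_b^0$ and $z_b^1$ is an output of the generator of
Theorem~\ref{thm:BRRY}, with width $6^R$ and error $6^{-R}/32$. Thus each block
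needs a pair of seeds. We draw the sequence of pairs using
Theorem~\ref{thm:rect}, with error $8^{-N}$.

Fix a twist $[p,p']$ of $\pi^a$ and two settings of $(x_p,x_{p'})$ that witness
its third condition. Let $b$ be a block containing $p$ or $p'$. For a string $x$
on $b$, let $x^0$ and $x^1$ be $x$ overwritten by the two settings. Call a value
of the tuple $\pi_b$ \emph{unlikely} if its probability is below $6^{-R}/16$.
Unlikely values have total probability below $1/16$, and conditioning on two
bits raises this to less than $1/4$. So there is an $x$ for which neither
$\pi_b(x^0)$ nor $\pi_b(x^1)$ is unlikely. Fix such an $x$, and call $b$
\emph{good} if
\[
\pi_b(z_b^0)=\pi_b(x^0)\qquad\text{and}\qquad\pi_b(z_b^1)=\pi_b(x^1).
\]

Suppose that the one or two end blocks $b,b'$ of the twist are good. The other
members of the system then ignore $y_b$ and $y_{b'}$, and $\pi^a$ ignores the
blocks between them. The settings $y_b=y_{b'}=0$ and $y_b=y_{b'}=1$ give
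distinct values of the same sign. So the twist survives.

With independent seeds, each end block is good with probability at least
$(6^{-R}/32)^2$. Each twist then has good end blocks with probability at least
$2\kappa$, independently of the other twists. By Chernoff's bound, fewer than
$\kappa N'$ twists do so with probability at most $e^{-\kappa N'/4}$. There are
at most $4^{N'}$ patterns of good and bad end blocks, and each pattern is a
product set. Hence Theorem~\ref{thm:rect} adds at most
$4^{N'}8^{-N}\le e^{-\kappa N'/4}$ to this probability.
\end{proof}

\subsection{The generator}

\paragraph{Parameters.}
For a large constant $C$, set
\begin{gather*}
m'=m+R,\qquad \gamma'=3^{-R}\gamma,\qquad
N=\lceil C\kappa^{-2}(m'+\log(1/\gamma'))\rceil,\\
\delta=2^{-(R+4)N},\qquad \Delta=\lceil\log^{1/3}n\rceil,\qquad
t=(8RN2^\Delta)^2 .
\end{gather*}
Choose $\ell=\Delta^2\cdot\poly(2^R/\gamma)$ so that the bound in
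Lemma~\ref{lem:rank} is at most $\gamma'/12$. All block maps below are drawn
from Lemma~\ref{lem:block}, with parameters $R$ and $N$.

For $0\le i<\log n$, let $j(i)=\Delta\lfloor i/\Delta\rfloor$. Define a
generator $Y_i(w)\in\B^{n/2^{j(i)}}$ as follows. From its seed $w$, it draws an
$(i-j(i))$-block map $Z'$ and an independent $\delta$-biased string
$y\in\B^{n/2^i}$. It outputs $Z'(y)$. We pad these seeds to a common length
$s=\tO(RN+R\log n)$.

\paragraph{Construction.}
Draw the following independently:
\begin{enumerate}
\item a $\delta$-biased string $D\in\B^n$;
\item for each multiple $j$ of $\Delta$ with $0\le j<\log n$, a $j$-block map
$Z_j$ and a $\delta$-biased string $D_j\in\B^{n/2^j}$;
\item a uniform matrix $V\in\F_2^{\ell\times s}$, and a uniform
$u_i\in\F_2^\ell$ for each $i$.
\end{enumerate}
The output is
\[
X=D+\sum_j Z_j\Big(D_j+\sum_{i:\,j(i)=j}Y_i(u_iV)\Big).
\]
The seed length is
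$O(s\Delta^{-1}\log n+\ell s+\ell\log n)=\tO(\log^{5/3}n)\cdot\poly(2^R/\gamma)$.

\subsection{Proof of Theorem~\ref{thm:products}}

Write $\mu(W)=\Pr[U_n\in W]$. Split $W$ according to the signs of the $R$
products. Each nonempty part is an affine subspace of codimension at most $m'$.
On it, $\phi$ is a function of $(\pi^1[0],\dots,\pi^R[0])\in\F_3^R$, with at most
$3^R$ Fourier coefficients, each of absolute value at most $1$. It therefore
suffices to prove
\begin{equation}\label{eq:goal}
\big|\E[\omega^{F(X)}\one_W(X)]-\E[\omega^F\one_W]\big|\le\gamma'\mu(W)
\end{equation}
whenever $W$ has codimension at most $m'$ and $F=\sum_a\alpha_a\pi^a[0]$. We
discard the products with $\alpha_a=0$.

\paragraph{Choosing the scale.}
Let $i\ge0$ be minimal such that there is no $(i+1)$-separated family of $N$
twists. Then $i<\log n$. If $i\geq1$, there is an $i$-separated family of $N$
twists. Put $j=j(i)$.

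Repeatedly take the remaining twist with the leftmost right endpoint, mark the
$(i+1)$-block containing that endpoint, and discard all twists that meet this
block. The chosen twists are $(i+1)$-separated, so fewer than $N$ blocks are
marked. The at most $N$ \emph{gaps} left by the marked blocks contain no twists.

Let $X'$ be obtained from $X$ by replacing the single seed $u_iV$ with an
independent uniform $w$. The next two claims add up to \eqref{eq:goal}.

\begin{claim}\label{claim:ideal}
$\big|\E[\omega^{F(X')}\one_W(X')]-\E[\omega^F\one_W]\big|\le\gamma'2^{-m'}/2$.
\end{claim}

\begin{proof}
By the Fourier expansion of $\one_W$, we may replace $\one_W$ with a character
$\chi$. Fix all randomness except $Z_j$ and $w$. Then
\[
X'=x^0+Z_j(x^1+Z'(y))
\]
for fixed strings $x^0$ and $x^1$.

For fixed $Z_j$ and $Z'$, the string $X'$ is affine in $y$, and each of its
$i$-blocks depends on one bit of $y$. By Claim~\ref{claim:free}, the value
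$\omega^{F(X')}\chi(X')$ is determined by two bits for each marked block, $R$
signs for each gap, and $\chi(X')$. These are at most $(R+2)N+1$ affine forms in
$y$. We may therefore make $y$ uniform, at a cost of at most $2^{-N}$.

If $i=0$, both block maps are the identity. Then $X'$ is uniform and we are
done.

If $i\ge1$, start with $N$ twists that are $i$-separated. Apply
Lemma~\ref{lem:block} to $Z_j$. The survivors are $(i-j)$-separated, so we can
apply it again to $Z'$. Except with probability $4e^{-\kappa^2N/4}$, the
resulting system in $y$ has at least $\kappa^2N$ disjoint twists.
Claim~\ref{claim:mix} applies both to this system and to the original one. The
total error is at most
\[
2^{-N}+4e^{-\kappa^2N/4}+2^{R+1}\cdot0.94^{\kappa^2N}\le\gamma'2^{-m'}/2.\qedhere
\]
\end{proof}

\begin{claim}\label{claim:switch}
$\big|\E[\omega^{F(X)}\one_W(X)]-\E[\omega^{F(X')}\one_W(X')]\big|
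\le\gamma'\mu(W)/2$.
\end{claim}

\begin{proof}
Fix $Z_j$. In both experiments write $w$ for the seed given to $Y_i$, and write
the output as $A+B$, where
\[
A=Z_j(D_j+Y_i(w)).
\]
Since $Z_j$ is affine, $B$ does not involve $D_j$, $u_i$ or $w$. Given $(w,V)$,
the strings $A$ and $B$ are independent. The law of $A$ depends only on $w$, and
the law of $B$ depends only on $V$.

\emph{The rank.} Consider the matrix $F(A+B)$, where $A$ ranges over the image
of $Z_j$ and $B$ ranges over $\B^n$. Partition $[n]$ into the gaps and the
$j$-blocks inside the marked blocks. Since $i+1-j\le\Delta$, this gives
intervals $I_1,\dots,I_h$ with $h\le N(2^\Delta+1)$. For each member of the
system,
\[
\pi^a[0]=\sum_{k=1}^h\pi^a_{I_k}[0]\prod_{k'>k}\sgn(\pi^a_{I_{k'}}).
\]
A product of signs, evaluated at $A+B$, has rank one. If $I_k$ is a gap, then
$\pi^a_{I_k}[0]$ has the form $c+c'\sgn(\pi^a_{I_k})$, and so has rank at most
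two. If $I_k$ is a $j$-block, then $A$ takes at most two values on it, and the
rank is again at most two. Thus $F(A+B)$ has rank at most $2Rh$. For each
$c\in\F_3$, the Boolean matrix
\begin{equation}\label{eq:lowrank}
\one[F(A+B)=c]=1-(F(A+B)-c)^2
\end{equation}
has rank at most $1+(2Rh+1)^2\le t$.

\emph{The conditioning.} Write $W=\{x:\lambda(x)=\xi_0\}$, where $\lambda$ is a
surjective linear map. Let $\mathcal I$ be the image of the affine map
$\lambda\circ Z_j$, and put $\beta=2^{m'}\delta\le\gamma'/100$. The strings
$D_j$ and $D$ are $\delta$-biased. Hence, for \emph{every} $w$, \emph{every} $V$
and every $\xi\in\mathcal I$,
\[
\Pr[\lambda(A)=\xi\mid w]=\frac{1\pm\beta}{|\mathcal I|},\qquad
\Pr[\lambda(B)=\xi_0+\xi\mid V]=(1\pm\beta)\mu(W).
\]
Summing over $\xi$ gives
\begin{equation}\label{eq:cond}
\Pr[F(A+B)=c,\ A+B\in W\mid w,V]=(1\pm3\beta)\,\mu(W)\,\Psi_c(w,V),
\end{equation}
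where
\[
\Psi_c(w,V)=\E_{\xi\in\mathcal I}
\Pr\big[F(A+B)=c\mid w,\ V,\ \lambda(A)=\xi,\ \lambda(B)=\xi_0+\xi\big].
\]

Now choose $\xi\in\mathcal I$ uniformly. For each $w$, sample a string $A(w)$
from the conditional law of $A$. Independently, for each $V$, sample a string
$B(V)$ from the conditional law of $B$. This expresses $\Psi_c$ as an average of
matrices $\one[F(A(w)+B(V))=c]$. By \eqref{eq:lowrank}, each has rank at most
$t$.

By Lemma~\ref{lem:rank}, the expectations of $\Psi_c$ in the two experiments
differ by at most $\gamma'/12$. Applying \eqref{eq:cond} to the three values of
$c$ bounds the total difference by
$3(\gamma'/12+6\beta)\mu(W)\le\gamma'\mu(W)/2$.
\end{proof}

This completes the proof of Theorem~\ref{thm:products}.

\section{Fooling width-3 ROBPs with relative error}\label{sec:relative}

In this section we prove Theorem~\ref{thm:relative}. Following \cite{MRT19}, we
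cut a restricted program where its width drops to two, and keep only the last
few pieces that can merge two states. Our seed length allows much stronger
restrictions than theirs, so two restrictions suffice.

\subsection{Segments}

A layer is \textsf{colliding} if one of its maps is not injective. A
\textsf{segment} is a width-$3$ program with two distinct entry states, named
$0$ and $1$, followed by a fixed map from its last three states to $\B$. On each
input it defines a map $\psi:\B\to\B$. It \textsf{merges} on that input if
$\psi$ is constant. It is \textsf{merging} if it merges on some input.

A non-injective map on three states factors through $\B$. We can therefore cut a
restricted width-$3$ program at every layer that is fixed to a non-injective
map. This writes the program as a composition of segments, evaluated at $0$.

\begin{claim}\label{claim:segment}
A non-merging segment has the form $\psi(t)=t+\lambda(x)$ with $\lambda$ affine.
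A merging segment with fewer than $b$ colliding layers merges with probability
at least $64^{-b}$. If it has no colliding layers, then it is determined by one
$S_3$-product and merges with probability at least $1/32$.
\end{claim}

\begin{proof}
Consider a non-merging segment. After any prefix of the input, the paths from
the entry states occupy two distinct states, and these compute complementary
functions of the remaining input. Any two pairs of states among three intersect.
So all functions obtained from $\psi(0)$ by fixing a prefix of a given length
agree up to complement. In particular, the derivative of $\psi(0)$ in $x_p$ does
not depend on later variables. All mixed second derivatives vanish, so $\psi(0)$
is affine.

A segment with fewer than $b$ colliding layers consists of these layers and at
most $b$ products over $S_3$. Fix an input on which it merges. By
Fact~\ref{fact:min}, a random input gives the same colliding bits and the same
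products with probability at least $2^{-(b-1)}32^{-b}$. This proves the
remaining assertions.
\end{proof}

\subsection{Simplification under two restrictions}

Let $q=\lceil\sqrt{\log n}\,\rceil$. Draw $\rho_1$ and $\rho_2$ independently
from Theorem~\ref{thm:FK}, with $d=38q$ and $\delta=n^{-230}$. Let $\rho$ apply
$\rho_1$, and then apply $\rho_2$ to the variables that are still live. Its seed
length is $\tO(\log^{3/2}n)$.

Call a restricted program $h$ \textsf{$r$-simple} if there are Boolean functions
$h^-\le h\le h^+$ such that
\[
\E[h^+-h^-]\le(31/32)^r+n^{-3},
\]
and $h^-,h^+$ are determined by a disjoint system of at most $2r$ products on
the live variables of $h$.

\begin{lemma}\label{lem:simple}
Let $h$ be a width-$3$ ROBP and let $r\ge1$. To each $\rho$ we can associate a
set $C$ of at most $6q$ live variables of $h$, with the following property. With
probability at least $1-n^{-3}$ over $\rho$ and a uniform assignment $\alpha$ to
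$C$, the program $h|_{\rho,\alpha}$ is $r$-simple. If $h$ is leaky, each of the
$2r$ products is determined by its sign.
\end{lemma}

\begin{proof}
Put $b=6q$ and $Q=6\log n$. On the failure events below that depend only on
$\rho$, we set $C=\emptyset$.

\emph{The first restriction.} For each colliding layer, designate a value of its
variable that selects a non-injective map. Take a run of at most $Q$ colliding
layers, consecutive among the colliding layers. At least $b$ of them stay live
under $\rho_1$ with probability at most $Q^b(2^{-db}+\delta)\le n^{-6}$.

Now suppose that the run has exactly $Q$ layers, fewer than $b$ are live, and
none is fixed to its designated value. A uniform completion of $\rho_1$ then
avoids all designated values in the run with probability at least $2^{-b}$. By
the first item of Theorem~\ref{thm:FK}, this situation has probability at most
$2^b(2^{-Q}+\delta)=n^{-6+o(1)}$.

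Take a union bound over the runs. Except with probability $n^{-5+o(1)}$, every
segment of $h|_{\rho_1}$ has fewer than $b$ colliding layers. Fix such a
$\rho_1$.

Let $N_1=\lceil7\cdot64^b\ln n\rceil$. The \emph{tail} is the shortest suffix of
segments that contains $N_1$ merging segments, or the whole program if there are
fewer. By Claim~\ref{claim:segment}, a proper tail defines a non-constant map
with probability at most $n^{-7}$. Let $C_1$ consist of the variables of the
colliding layers in the merging segments of the tail. Then
$|C_1|\le bN_1\le2^{37q}$.

\emph{The second restriction.} At least $b$ variables of $C_1$ stay live under
$\rho_2$ with probability at most $2^{37qb}(2^{-38qb}+\delta)\le2n^{-6}$.
Otherwise let $C$ be the live part of $C_1$, and assign it by $\alpha$.

A width-$9$ ROBP can test whether the tail map is non-constant. Apply
Theorem~\ref{thm:FK} and Markov's inequality. Except with probability $2n^{-4}$
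over $(\rho_2,\alpha)$, a proper tail is now non-constant with probability at
most $n^{-3}$. The failure probabilities sum to less than $n^{-3}$.

\emph{The sandwich.} All of $C_1$ is now fixed. Cut each formerly merging
segment of the tail again at its fixed non-injective maps. By
Claim~\ref{claim:segment}, the tail becomes a composition of affine shifts and
of merging segments without colliding layers. Combine adjacent shifts. Each
shift can be computed by an $S_3$-product that uses a single transposition.

Suppose that at least $r$ merging segments remain. Take the last $r$ of them and
the shifts that follow them. These are at most $2r$ products. They determine the
output whenever one of the $r$ segments merges, which fails with probability at
most $(31/32)^r$.

If fewer remain, at most $2r$ products determine the whole tail map. They
determine the output always if the tail is the whole program, and with
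probability at least $1-n^{-3}$ otherwise.

In both cases, let $h^-$ and $h^+$ equal the output where it is determined. Set
$h^-=0$ and $h^+=1$ elsewhere. Finally, every bijection in a leaky program fixes
the dead state, so a product of such bijections is determined by its sign.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relative}}

Choose $r=O(\log(2/\gamma))$ with $4(31/32)^r\le\gamma/2$. The distribution $\D$
draws $\rho$ and fills the live variables from an independent copy of $X$. Here
$X$ is given by Theorem~\ref{thm:products}, with $R=8r$, error $\gamma/2$, and a
sufficiently large $m=O(\log n)$. The seed length is as claimed.

Apply Lemma~\ref{lem:simple} to each factor of $g$ with parameter $r$, and to
each factor of $e$ with parameter $\lceil100\ln n\rceil$. Let $C$ be the union
of the resulting sets, and let $\alpha\in\B^C$. Call $(\rho,\alpha)$ \emph{good}
if all the factors are simple. For uniform $\alpha$, this fails with probability
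at most $8n^{-3}$.

Fix a good pair. Write $\bar g=\E[g|_{\rho,\alpha}]$ and
$\bar e=\E[e|_{\rho,\alpha}]$. Multiplying the sandwiches gives
$g^-\le g|_{\rho,\alpha}\le g^+$ and $e^-\le e|_{\rho,\alpha}\le e^+$, with
\[
\E[g^+-g^-]\le\gamma/2+O(n^{-3}),\qquad \E[e^+-e^-]=O(n^{-3}).
\]
The functions $g^\pm$ are determined by a disjoint system of at most $R$
products. The functions $e^\pm$ are determined by $O(\log n)$ parities of other
variables. So $\{x:x_C=\alpha,\ e^\pm(x)=1\}$ is a disjoint union of affine
subspaces of codimension at most $m$. Summing Theorem~\ref{thm:products} over
these subspaces gives
\[
\Big|2^{|C|}\E\big[\one[X_C=\alpha]\,g^\pm(X)e^\pm(X)\big]-\E[g^\pm]\E[e^\pm]\Big|
\le\frac\gamma2\E[e^\pm].
\]
Consequently
\[
\Big|2^{|C|}\E\big[\one[X_C=\alpha]\,(ge)|_\rho(X)\big]-\bar g\bar e\Big|
\le\gamma\bar e+O(n^{-3}).
\]

For every pair, Theorem~\ref{thm:products} also gives
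$\Pr[X_C=\alpha]\le2\cdot2^{-|C|}$. So the bad pairs contribute $O(n^{-3})$ in
total. Averaging over $\alpha$ and $\rho$, we get
\[
\Big|\E_{\D}[ge]-\E_\rho\E[(ge)|_\rho]\Big|\le\gamma\E_\rho\E[e|_\rho]+O(n^{-3}).
\]
Both $ge$ and $e$ are unordered ROBPs of width $4$. By Theorem~\ref{thm:FK},
$\rho$ preserves their expectations up to $2\delta$. The theorem follows. \qed

\section{The generator for width-4 ROBPs}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. Fix a width-$4$ ROBP. For an
interval $I=(s,t]$ of variables, let $B_I(x)$ be the $0/1$ matrix of the map
$V_s\to V_t$, and let $M_I=\E[B_I]$. The norm of a matrix is the largest
$\ell_1$-norm of a row. For a stochastic matrix $M$, let $\tau(M)$ be the
largest statistical distance between two of its rows. This is Dobrushin's
coefficient, and it satisfies $\tau(MM')\le\tau(M)\tau(M')$.

\subsection{Finding the rails}

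\begin{definition}
A pair of \textsf{rails} on $(s,t]$ is a choice of distinct states
$a_i,b_i\in V_i$ for $s\le i\le t$. For $i<j$, let $e^a_{ij}$ indicate that the
path from $a_i$ next meets the rails at $b_j$. Define $e^b_{ij}$ symmetrically.
The \textsf{crossing weight} is $\sum_{s\le i<j\le t}\E[e^a_{ij}+e^b_{ij}]$. An
interval is \textsf{$\eta$-calm} if it has rails of crossing weight at most
$\eta$.
\end{definition}

Only two states in each $V_i$ lie off the rails. Hence $e^a_{ij}$ and $e^b_{ij}$
are leaky ROBPs on the variables in $(i,j]$.

\begin{claim}\label{claim:rails}
If $\tau(M_I)\ge0.9$, then $I$ is $12$-calm.
\end{claim}

\begin{proof}
Let $I=(s,t]$. For $A\subseteq V_t$, let $q(v)$ be the probability of reaching
$A$ from $v$. By assumption, we can choose $A$ and $u,u'\in V_s$ with
$q(u)\le0.1$ and $q(u')\ge0.9$. Along a random path, $q$ is a martingale.

The path from $u$ has $q\le1/3$ at time $i$ with probability at least $0.7$. So
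it reaches some $a_i$ with $q(a_i)\le1/3$ with probability at least $1/6$.
Similarly, the path from $u'$ reaches some $b_i$ with $q(b_i)\ge2/3$ with
probability at least $1/6$. These states are our rails.

The path from $u$ makes at least $\frac16\sum_{i<j}\E[e^a_{ij}]$ crossings from
rail $a$ to rail $b$ in expectation. Each crossing takes $q$ from at most $1/3$
to at least $2/3$. From any value at most $1/3$, a nonnegative martingale ever
reaches $2/3$ with probability at most $1/2$. The expected number of crossings
is therefore at most $\sum_{k\ge1}2^{-k}=1$. Thus $\sum\E[e^a_{ij}]\le6$, and
the other direction is symmetric.
\end{proof}

\begin{lemma}\label{lem:partition}
For $\eps,\eta\in(0,1/2)$, there is a partition of $[n]$ into consecutive
intervals $I_0,\dots,I_L$, with $L=O(\log(1/\eps)/\eta)$, such that:
\begin{enumerate}
\item each of $I_1,\dots,I_L$ is $\eta$-calm or is a single variable;
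\item either $I_0$ is empty or $\tau(M_{I_1}\cdots M_{I_L})\le\eps/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove the longest suffix $I$ with $\tau(M_I)\ge0.9$, which may be empty, and
the single variable before it. Together they have $\tau<0.9$. Do this
$O(\log(1/\eps))$ times, or until nothing is left. Let $I_0$ be the remainder.
This gives the second item.

Each removed $I$ has rails of crossing weight at most $12$. Repeatedly cut from
$I$ the longest prefix on which these rails have weight at most $\eta$, and the
single variable after it. Crossing weight is superadditive over disjoint
intervals, so there are at most $12/\eta+1$ rounds.
\end{proof}

\subsection{The two-rail expansion}

\begin{lemma}\label{lem:expand}
Let $\eta\le1$, let $I$ be $\eta$-calm or a single variable, and let $f$ be an
entry of $B_I$. There are functions
\[
\tilde f=\sum_{\nu=1}^{O(n^3)}\pm g_\nu e_\nu,\qquad
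f^{\mathrm{err}}=\sum_{\nu=1}^{O(n^5)}e'_\nu
\]
with the following properties.
\begin{enumerate}
\item Everywhere, $|f-\tilde f|\le f^{\mathrm{err}}$ and $|\tilde f|\le n+1$.
\item $\sum_\nu\E[e_\nu]\le3$ and $\E[f^{\mathrm{err}}]\le\eta^2$.
\item Each $g_\nu$ is a product of at most two width-$3$ ROBPs. Each $e_\nu$ is
a product of at most two leaky ROBPs, and each $e'_\nu$ of at most three. The
programs in any one term read disjoint intervals.
\end{enumerate}
\end{lemma}

\begin{proof}
For a single variable, take $\tilde f=f$. Otherwise let $I=(s,t]$, and let $f$
indicate that $v\in V_s$ is mapped to $z\in V_t$. For any state $u$, let $f_u$
indicate that the path from $u$ ends at $z$.

Let $P^a$ be the width-$3$ program obtained by deleting every $b_k$ and
redirecting its incoming edges to $a_k$. Let $g^a_{ij}$ indicate that $P^a$
takes $a_i$ to $a_j$, and let $g^a_i$ indicate that it takes $a_i$ to $z$.
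Define $g^b_{ij}$ and $g^b_i$ symmetrically. We claim that
\begin{equation}\label{eq:expand}
f_{a_i}=g^a_i+\sum_{i\le j<k\le t}g^a_{ij}\,e^a_{jk}\,(f_{b_k}-f_{a_k}).
\end{equation}

Fix an input. Let $k_1<\dots<k_h$ be the times at which the path of $P^a$ from
$a_i$ is redirected, and put $k_0=i$. We have $g^a_{ij}e^a_{jk}=1$ exactly when
$k\in\{k_1,\dots,k_h\}$ and $j$ is the time of the previous visit to rail $a$.
The original program takes $a_{k_{l-1}}$ to $b_{k_l}$, so
$f_{b_{k_l}}=f_{a_{k_{l-1}}}$. The sum therefore telescopes to
$f_{a_i}-f_{a_{k_h}}$. There are no redirections after $k_h$, so
$f_{a_{k_h}}=g^a_i$. This proves \eqref{eq:expand}.

In particular, $|f_{a_i}-g^a_i|\le\sum_{i\le j<k}e^a_{jk}$, and the same holds
for rail $b$. Define
\[
\tilde f_{a_i}=g^a_i+\sum_{i\le j<k}g^a_{ij}e^a_{jk}(g^b_k-g^a_k),\qquad
f^{\mathrm{err}}_{a_i}=\sum_{i\le j<k\le j'<k'}e^a_{jk}(e^a_{j'k'}+e^b_{j'k'}).
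\]
Then $|f_{a_i}-\tilde f_{a_i}|\le f^{\mathrm{err}}_{a_i}$. Disjoint intervals
are independent, so $\E[f^{\mathrm{err}}_{a_i}]\le\eta^2$. The leaky parts of
the terms of $\tilde f_{a_i}$ have expectations summing to at most $1+2\eta$,
where an empty product counts as $1$. Also $|\tilde f_{a_i}|\le1+h\le n+1$. Make
the symmetric definitions for $b_i$.

Finally, for a rail state $u$, let $e_u$ indicate that $u$ is the first rail
state on the path from $v$. Let $e_*$ indicate that this path avoids the rails
and ends at $z$. These events are disjoint, and leaky ROBPs compute them. Since
$f=e_*+\sum_ue_uf_u$, we may take $\tilde f=e_*+\sum_ue_u\tilde f_u$ and
$f^{\mathrm{err}}=\sum_ue_uf^{\mathrm{err}}_u$.
\end{proof}

\subsection{Joining the intervals}

Let $\Sigma$ be an alphabet of size $n^4$, and let $G\in\Sigma^n$ be the output
of the INW generator \cite{INW94} with expansion parameter $\lambda$. Recall its
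definition. At height $0$, the seed is a single symbol. At height $h$, the seed
is a random edge of a regular expander of degree $\poly(1/\lambda)$ on the seeds
of height $h-1$, and the two endpoints generate the two halves of the output.
Every symbol $G_p$ is uniform, and the seed length is
$O(\log n\cdot\log(2/\lambda))$.

The following is the usual INW analysis, stopped at the dyadic intervals that do
not cross a boundary.

\begin{lemma}\label{lem:INW}
Take a width-$4$ ROBP over $\Sigma$. Let $\tM_I$ be its expected transition
matrix on $I$ when the input is $G$. For any partition of $[n]$ into consecutive
intervals $I_0,\dots,I_L$,
\[
\big\|\tM_{[n]}-\tM_{I_0}\cdots\tM_{I_L}\big\|=O(\lambda L^2\log n).
\]
\end{lemma}

\begin{proof}
If a dyadic interval $J$ has halves $J'$ and $J''$, the expander mixing lemma
gives $\|\tM_J-\tM_{J'}\tM_{J''}\|\le16\lambda$. Starting from $[n]$, split
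every dyadic interval that is not contained in a single $I_k$. There are at most
$L\log n$ splits, and stochastic matrices have norm $1$. So $\tM_{[n]}$ is
within $16\lambda L\log n$ of the product of $\tM_J$ over the resulting
intervals $J$.

Now replace all layers outside $I_k$ by the identity. The same argument shows
that $\tM_{I_k}$ is equally close to the product over those $J$ that lie in
$I_k$. Adding the errors proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

If $\eps<1/\log n$, Nisan's generator already has the claimed seed length. So
assume $1/\log n\le\eps<1/2$. For a small constant $c>0$, set
\[
\eta=\frac{c\,\eps}{\log(1/\eps)},\qquad \gamma=\eta^4,\qquad
\lambda=\frac{\eta^4}{\log n}.
\]

\paragraph{The generator.}
Draw a table $T\in\B^{[n]\times\Sigma}$ from Theorem~\ref{thm:relative}, with
parameter $\gamma$ and length $n^5$. Its coordinates are ordered
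lexicographically. Independently draw $G$. The output is the string $T[G]$
defined by
\[
T[G]_p=T(p,G_p)\qquad(p\in[n]).
\]
The seed length is $\tO(\log^{5/3}n)\cdot\poly(1/\eps)$.

For a fixed table, our program becomes a width-$4$ program over $\Sigma$. Its
matrices are $\tM_I=\E_G[B_I(T[G])]$.

\begin{claim}\label{claim:conc}
If $I$ is $\eta$-calm or a single variable, then $\E_T\|\tM_I-M_I\|=O(\eta^2)$.
\end{claim}

\begin{proof}
Fix an entry $f$ of $B_I$, and take $\tilde f$ and $f^{\mathrm{err}}$ from
Lemma~\ref{lem:expand}. Put $\mu=\E[\tilde f]$, so that $|\mu-\E[f]|\le\eta^2$.
For fixed $G$, the positions $(p,G_p)$ are increasing. So
Theorem~\ref{thm:relative} applies to each term, with additive error $n^{-10}$.
Summing over the terms gives
\[
\E_T[\tilde f(T[G])]=\mu\pm O(\gamma+1/n),\qquad
\E_T[f^{\mathrm{err}}(T[G])]=O(\eta^2+1/n).
\]

Let $G'$ be an independent copy of $G$. Except with probability
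$n/|\Sigma|=n^{-3}$, we have $G_p\ne G'_p$ for every $p$. In that case $T[G]$
and $T[G']$ use disjoint parts of the table. Theorem~\ref{thm:relative} then
applies to the product of any two terms, and gives
\[
\E_T\big[\tilde f(T[G])\,\tilde f(T[G'])\big]=\mu^2\pm\big(9\gamma+O(n^{-4})\big).
\]
The exceptional pairs $(G,G')$ contribute $O(1/n)$, because $|\tilde f|\le n+1$.
Combining the two moments,
\[
\E_T\Big[\big(\E_G[\tilde f(T[G])]-\mu\big)^2\Big]=O(\gamma+1/n)=O(\eta^4).
\]
The claim follows from the Cauchy--Schwarz inequality and
$|f-\tilde f|\le f^{\mathrm{err}}$.
\end{proof}

Take the partition given by Lemma~\ref{lem:partition}. Lemma~\ref{lem:INW} holds
for every table. Together with Claim~\ref{claim:conc}, it gives
\[
\E_T\big\|\tM_{[n]}-\tM_{I_0}M_{I_1}\cdots M_{I_L}\big\|
=O(\lambda L^2\log n+L\eta^2)\le\eps/2,
\]
provided that $c$ is small enough. If $I_0$ is empty, then
$\tM_{I_0}=M_{I_0}$. Otherwise $\tau(M_{I_1}\cdots M_{I_L})\le\eps/2$, so
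replacing $\tM_{I_0}$ by $M_{I_0}$ changes the acceptance probability by at most
$\eps/2$. In both cases the generator $\eps$-fools the program. \qed

\end{document}
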